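\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}{Lemma}[theorem]
\newcommand{\crit}{\operatorname{cr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\Ap}{\mathrm{Ap}}
\newcommand{\Fe}{\mathrm{Fe}}
\newcommand{\Nat}{\mathrm{Nat}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\res}{{\restriction}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\bf On the strength of the Laver--Steel theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Let $j:V_\lambda\to V_\lambda$ be a nontrivial elementary embedding, $\lambda$ a limit ordinal, with critical sequence $\kappa_0<\kappa_1<\cdots$. Let $\mathcal A_j$ be the algebra generated by $j$ under application, and let $f(n)$ be the number of critical points of members of $\mathcal A_j$ strictly between $\kappa_n$ and $\kappa_{n+1}$. The main theorem of Laver [10], obtained with Steel, is that every $f(n)$ is finite.

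The theorem has an arithmetical form. There is a unique left distributive operation on $\{0,\dots,2^r-1\}$ with $a\cdot1=a+1 \bmod 2^r$. The resulting algebra $A_r$ is the $r$th Laver table. If $\pi_r(a)$ is the period of the row of $a$ in $A_r$, the theorem yields
\[
\lim_{r\to\infty}\pi_r(1)=\infty. \tag{U}
\]
Put $F(0)=0$, and let $F(n+1)$ be the largest $r$ with $\pi_r(1)\le 2^{F(n)}$. Then (U) says that $F$ is total. By Theorems 11 and 12 of [10], $F(n)$ counts the critical points below $\kappa_n$. Thus $f(n)=F(n+1)-F(n)-1$, and we use this to define $f$ when no embedding is given.

Laver asked whether statements such as (U) can be proved in ZFC. Dougherty [3] showed that $F$ outgrows the Ackermann function. Dougherty and Jech [4] showed that (U) is equivalent to the freeness of the algebra generated by $1$ in the inverse limit of the $A_r$, and that it is unprovable in primitive recursive arithmetic. The strongest earlier result we know is due to Qi [11]: $F$ dominates the provably total recursive functions of Peano arithmetic. See also [1, \S5].

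Here we find the exact strength of (U). Let HUGE be ZFC together with the axioms ``there is an $n$-huge cardinal,'' one for each $n$. A theory is 1-consistent if all its $\Sigma^0_1$ theorems are true. We prove in ZFC that \emph{{\rm(U)} holds if and only if {\rm HUGE} is 1-consistent, and in that case $f$ eventually dominates every provably total recursive function of {\rm HUGE}}. In particular (U) implies the consistency of ZFC with huge cardinals. So the answer to Laver's question is negative, unless ZFC is inconsistent.

The new part is the passage from (U) to large cardinals. The sufficiency of $n$-huge cardinals for all $n$ is, to our recollection, an observation of Laver reported at the end of [4]; we include a proof of the form we need.

For the new direction we use the limit of the tables, acting on $\omega$ as in [4], as a Kripke frame for second order logic. Formulas carry labels, and the conclusion of an inference need only hold after its labels have been shifted. All correct labellings of a formula turn out to be equivalent, and this makes a suitable member of the algebra act as an elementary embedding. Falsity is read as ``a certain label has reached $m$.'' A natural number can be raised only finitely often below $m$, and from this we get a well founded relation on whose ranks the embedding acts nontrivially.

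The treatment of falsity is a variant of Friedman's translation [5]. Recovering large cardinals from a finite statement through a constructible hierarchy is in the spirit of [6]. At the end we force the axiom of choice while keeping an embedding, an idea of Woodin (see [7, \S6.3]), using Silver's master conditions (see [2]).

Here is the plan. Lemmas 1 and 2 concern the algebra, and Lemma 3--Theorem 6 set up the semantics. Theorem 7 and Corollary 8 apply it to a second order theory $S$. Lemmas 9--11 turn models of $S$ into models with $n$-huge cardinals. Lemma 12 is the converse, and Theorem 13 is the main result. We work in ZFC, refer to [8] for large cardinals, and \emph{assume {\rm(U)} through Corollary 8}.

\medskip

We need the following facts, proved in [4, \S3]. Each $A_r$ has an associative operation $\circ$ with identity $0$ such that, writing $ab$ for $a\cdot b$,
\[
(a\circ b)c=a(bc),\quad a(b\circ c)=ab\circ ac,\quad a\circ b=ab\circ a,\quad 0a=a,\quad a0=0 .
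\]
Reduction modulo $2^r$ is a homomorphism from $A_{r+1}$ to $A_r$ for both operations, so both are defined on the 2-adic integers. For a 2-adic integer $a$, the period $\pi_r(a)$ divides $2^r$, and equals $2^r$ iff $a\equiv0 \bmod 2^r$. Also $\pi_r(a)\le\pi_{r+1}(a)\le2\pi_r(a)$, and $ab\equiv 0\bmod 2^r$ iff $\pi_r(a)$ divides $b$.

Let $E$ be the closure of $\{0,1\}$ under $\cdot$ and $\circ$ in the 2-adic integers. It contains every natural number, since $a\cdot 1=a+1$. Through Corollary 8 we write $\id$ and $j$ for the members $0$ and $1$ of $E$, and exponents on members of $E$ denote powers under $\circ$. Let $\crit a$ be the exponent of $2$ in $a$, with $\crit\id=\infty$. For $n\le\infty$ put
\[
a(n)=\sup\{r:\pi_r(a)\le2^n\}.
\]
Thus $F(n)=j^n(0)$. It will be clear from the argument whether $a(\ )$ denotes this function or the product in $E$.

\begin{lemma}[{cf.\ [4]}]
Each $a\in E$ is a strictly increasing map of $\omega$ into $\omega$, bounded pointwise by a power of $j$. Moreover $(a\circ b)(n)=a(b(n))$ and $\crit(ab)=a(\crit b)$, and $a(n)=n$ iff $n<\crit a$.
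\end{lemma}

\begin{proof}
We have $ab\equiv0\bmod2^r$ iff $\pi_r(a)\le2^{\crit b}$, so $\crit(ab)=a(\crit b)$. Taking critical points in $(a\circ b)c=a(bc)$, with $\crit c=n$, gives the formula for $\circ$. Clearly $a$ is nondecreasing and $a(n)\ge n$. Hence
\[
(ab)(n)\le(ab)(a(n))=a(b(n)).
\]
By induction on terms, each $a$ is bounded by a power of $j$, and these take finite values by (U). Since periods at most double, $a(n+1)>a(n)$. Finally, $a(n)=n$ iff $\pi_{n+1}(a)=2^{n+1}$ iff $n<\crit a$.
\end{proof}

It follows that $\crit(a\circ b)=\min(\crit a,\crit b)$. Also, for all $p,q\in\omega$ there is an $e\in E$ with $\crit e=p$ and $e(p)>q$, namely a large power of any element with critical point $p$. We use these facts and the laws above freely.

Write $(t,n)\sim(t',n)$ if $c\circ t=c'\circ t'$ for some $c,c'\in E$ with $\crit c>t(n)$ and $\crit c'>t'(n)$. In that case $t$ and $t'$ agree on $\{0,\dots,n\}$. The relation is transitive: if also $d\circ t'=d'\circ t''$, then $d\circ c\circ t=dc'\circ d'\circ t''$. Let $[t,n]$ be the equivalence class of $(t,n)$. It plays the part of $t$ restricted to $n$.

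Let $D$ be freely generated from these classes and one more object, $\nil$, by a pairing operation $\langle x,y\rangle$. Define heights by
\[
|[t,n]|=t(n),\qquad |\nil|=-1,\qquad |\langle x,y\rangle|=\max(|x|,|y|).
\]
For $e\in E$ put $e[t,n]=[et,e(n)]$, $e\,\nil=\nil$, $e\langle x,y\rangle=\langle ex,ey\rangle$, and $e(-1)=-1$. The \emph{numerals} are $\underline0=\nil$ and $\underline{n+1}=\langle\underline n,\nil\rangle$.

An $l$-ary \emph{Kripke relation} is a set $X\subseteq E\times D^l$ such that $(d,\bar x)\in X$ implies $(e\circ d,e\bar x)\in X$ for all $e$. Put
\[
eX=\{(d,\bar x):(d\circ e,\bar x)\in X\}.
\]
This is an action of $(E,\circ)$ on Kripke relations. Write $\bar x\mathrel\varepsilon X$ for $(\id,\bar x)\in X$; this implies $e\bar x\mathrel\varepsilon eX$. Say that $X$ is \emph{bounded by} $p$ if $c(eX)=eX$ whenever $\crit c>e(p)$.

\begin{lemma}
\begin{enumerate}
\item[(i)] $(E,\circ)$ acts on $D$, $|ex|=e(|x|)$, and $ex=x$ if $|x|<\crit e$.
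\item[(ii)] If $[t,n]=[t',n]$, then $[e\circ t,n]=[e\circ t',n]$. If $\crit e>n$, then $e[t,n]=[e\circ t,n]$.
\item[(iii)] If $X$ is bounded by $p$, then $eX$ is bounded by $e(p)$.
\item[(iv)] If $[t,n]=[t',n]$, then $tx=t'x$ for $|x|\le n$, and $tX=t'X$ for $X$ bounded by $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $c\circ t=c'\circ t'$ we get $ec\circ et=ec'\circ et'$ and $ec\circ e\circ t=ec'\circ e\circ t'$. The first equation shows that the action is well defined, and the second gives the first part of (ii). For the rest of (ii), note that $e\circ t=(et)e\circ et$ and $\crit((et)e)>(et)(n)$. If $\crit e>t(n)$, it follows that $e[t,n]=[e\circ t,n]=[t,n]$. The remainder of (i), and (iii), are immediate. For (iv), $tx=c(tx)=c'(t'x)=t'x$, and likewise for $X$.
\end{proof}

We use a second order language with individual variables, relation variables, and the logical symbols $\to,\forall,\bot$. Negation is $\varphi\to\bot$, and the other connectives are classical abbreviations. Members of $D$ may occur as constants. There are function symbols for pairing and for the primitive recursive functions. The latter act on numerals as usual and give $\nil$ on other arguments. There is a unary predicate $\Fe$ (``feasible''), and there are predicates for the following relations on $D$:
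\begin{itemize}
\item equality, and the set $\Num$ of numerals;
\item $x\sqsubset y$ iff $|x|<|y|$;
\item $\Ap(z,x,y)$ iff $z=[t,n]$, $|x|<n$ and $y=tx$, for some $t,n$;
\item $R(z,x,y)$ iff $z=[v,n]$, $x=[t,n]$ and $y=[d\circ t\circ v,n]$, for some $n$ and some $v,t,d\in E$ with $\crit t,\crit d\ge\crit v$.
\end{itemize}
Every $e\in E$ commutes with the functions and maps each of these relations into itself.

\emph{Labelled formulas} are built from atomic formulas by forming
\[
A\to B,\qquad \forall^\theta x\,A,\qquad \forall^pX\,A,\qquad \sh\sigma A\qquad(\theta,p\in\omega,\ \sigma\in E).
\]
Each occurrence of $\bot$ or $\Fe$ also carries a label in $\omega$. The formula $eA$ results from $A$ by applying $e$ to all its constants and labels, including the $\sigma$'s.

A \emph{state} is a triple $s=(w,m,\nu)$, where $w\in E$, $m\in\omega$, and $\nu$ assigns members of $D$ and Kripke relations to the variables. Put
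\[
es=(e\circ w,m,e\nu),\qquad s*c=(wc)s .
\]
The first coordinate of $s*c$ is $w\circ c$, and the laws of $E$ give
\[
e(s*c)=(es)*c,\qquad (s*c)*d=s*(c\circ d)=(wc)(s*d). \tag{1}
\]
In evaluating a term $\tau$ at $s$, a constant $x$ receives the value $wx$. Thus $\tau^{es}=e\tau^s$. The predicates listed above have their stated meanings, and the other clauses for satisfaction are:
\begin{itemize}
\item $s\models X(\bar\tau)$ iff $\bar\tau^s\mathrel\varepsilon\nu(X)$;
\item $s\models\bot^\theta$ iff $m\le w(\theta)$;
\item $s\models\Fe^\theta(\tau)$ iff $\tau^s=\underline n$ for some $n\le w(\theta)$;
\item $s\models\sh\sigma A$ iff $s*\sigma\models A$;
\item $s\models A\to B$ iff for all $e$, $es\models A$ implies $es\models B$;
\item $s\models\forall^\theta x\,A$ iff $(es)[x:=y]\models A$ for all $e$ and all $y$ with $|y|<e(w(\theta))$;
\item $s\models\forall^pX\,A$ iff $(es)[X:=Y]\models A$ for all $e$ and all $Y$ bounded by $e(w(p))$.
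\end{itemize}

Fix $\theta\in\omega$. A labelled formula is \emph{at level} $\theta$ if its constants have height less than $\theta$, and all its labels on $\bot$, $\Fe$ and individual quantifiers equal $\theta$. A \emph{context} $\Delta$ assigns a natural number to each relation variable. A state is \emph{admissible} if $|\nu(x)|<w(\theta)$ for all $x$, and each $\nu(X)$ is bounded by $w(\Delta(X))$. If $s$ is admissible, so is $es$.

For $A$ at level $\theta$ define $b(A)=b_\Delta(A)$ as follows. It is $\max(\theta,\Delta(X))$ for $X(\bar\tau)$, and $\theta$ for other atomic formulas. Further,
\begin{gather*}
b(A\to B)=\max(b(A),b(B)),\qquad b(\sh\sigma A)=\sigma(b(A)),\\
b(\forall^\theta x\,A)=b(A),\qquad b_\Delta(\forall^pX\,A)=\max(p,b_{\Delta[X:=p]}(A)).
\end{gather*}

\begin{lemma}
\begin{enumerate}
\item[(i)] If $s\models A$, then $es\models A$.
\item[(ii)] $(w\circ e,m,\nu)\models A$ iff $(w,m,\nu)\models eA$.
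\item[(iii)] Let $A$ be at level $\theta$, $s=(w,m,\nu)$ admissible, and $\crit c>w(b(A))$. Then $cs\models A$ implies $s\models A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each part is an induction on $A$. In (i), the case of $\sh\sigma$ is (1), and the other cases are immediate. In (ii) only the case of $\sh\sigma$ needs a computation:
\[
(w\circ e,m,\nu)*\sigma=(w\circ e\sigma\circ e,\;m,\;(w(e\sigma))\nu).
\]
By induction this state satisfies $A$ iff $(w,m,\nu)*e\sigma$ satisfies $eA$.

In (iii), $c$ fixes everything on which an atomic $A$ depends, and the case of $\sh\sigma$ follows from (1). For the remaining cases note that $e(cs)=(ec)(es)$ and $\crit(ec)>e(w(b(A)))$.

Suppose $A$ is $B\to C$ and $es\models B$. Then $e(cs)\models B$ by (i), so $e(cs)\models C$, and $es\models C$ by induction.

Suppose $A$ is $\forall^pX\,B$ and $Y$ is bounded by $e(w(p))$. Then $ec$ fixes $Y$, so
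\[
(ec)\bigl((es)[X:=Y]\bigr)=(e(cs))[X:=Y]\models B.
\]
By induction $(es)[X:=Y]\models B$. Individual quantifiers are treated in the same way.
\end{proof}

Call $c\in E$ \emph{high} if $\crit c\ge\theta$. Let $\varphi$ be an unlabelled formula whose constants have height less than $\theta$. Its \emph{versions}, at level $\theta$ and in the context $\Delta$, are defined recursively. In each clause $\sigma$ must be high.
\begin{itemize}
\item An atomic formula is its own version, with the label $\theta$ if one is needed.
\item If $A,B$ are versions of $\varphi,\psi$ and $\sigma(\theta)>b(A)$, then $A\to\sh\sigma B$ is a version of $\varphi\to\psi$.
\item If $A$ is a version of $\varphi$ and $\sigma(\theta)>\theta$, then $\forall^\theta x\sh\sigma A$ is a version of $\forall x\,\varphi$.
\item Suppose $\sigma(\theta)>p>\theta$, and $p>\Delta(Y)$ for all $Y$ free in $\forall X\varphi$. If $A$ is a version of $\varphi$ in $\Delta[X:=p]$, then $\forall^pX\sh\sigma A$ is a version of $\forall X\varphi$.
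\end{itemize}
Versions always exist, and they remain versions when values of $\Delta$ are lowered. If $A$ is a version of $\varphi$ and $e$ fixes the constants of $\varphi$, then $eA$ is a version of $\varphi$ at level $e(\theta)$ in the context $e\circ\Delta$. In particular, if $\crit e>\theta$, then $eA$ is again a version at level $\theta$ in $\Delta$.

For a finite set $\Gamma$ of versions, write $\Gamma\Vdash B$ if there is a high $c$ such that
\[
s\models\Gamma\quad\text{implies}\quad s*c\models B\qquad\text{for all admissible }s.
\]
We say that $c$ is a \emph{witness}. Note that it does not depend on $m$. If $c$ witnesses $\Gamma\Vdash A$ and $d$ witnesses $\Gamma,A\Vdash B$, then $c\circ d$ witnesses $\Gamma\Vdash B$.

\begin{lemma}
Suppose the compound formulas below are versions.
\begin{enumerate}
\item[(i)] $A,\,A\to\sh\sigma B\Vdash B$, and $\forall^\theta x\sh\sigma B\Vdash B[\tau/x]$.
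\item[(ii)] If $\Gamma,A\Vdash B$, then $\Gamma\Vdash A\to\sh\sigma B$.
\item[(iii)] If $\Gamma\Vdash B$ in $\Delta[X:=p]$ and $X$ is not free in $\Gamma$, then $\Gamma\Vdash\forall^pX\sh\sigma B$. The corresponding rule holds for $\forall^\theta x$.
\item[(iv)] If $A$ is a version of $\forall X\varphi$ and $q\in\omega$, then $A\Vdash A'$ for some version $A'$ of $\forall X\varphi$ whose first quantifier has label at least $q$.
\item[(v)] Let $\forall^pX\sh\sigma B$ be a version of $\forall X\varphi$, and $C$ a version of $\psi(\bar x)$ with $b(C)\le p$. Then $B[C/X]$ is a version of $\varphi[\psi/X]$, and $\forall^pX\sh\sigma B\Vdash B[C/X]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $\sigma$ is a witness. For (ii) and (iii), let $c$ witness the hypothesis. We show that $d=\sigma c$ witnesses the conclusion. We have $\crit d\ge\sigma(\theta)$ and $d\circ\sigma=\sigma\circ c$. By (1) and Lemma 3(i),
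\[
s'*c\models B\quad\text{implies}\quad s'*d\models\sh\sigma B. \tag{2}
\]
Let $s\models\Gamma$ be admissible and let $e\in E$. Put $s'=es$, with first coordinate $w'$. Then $s'\models\Gamma$ and $e(s*d)=s'*d$.

For (ii), suppose $s'*d\models A$. Since $\crit d>b(A)$, Lemma 3(iii) gives $s'\models A$. So $s'*c\models B$, and (2) applies.

For (iii), $\crit d>p$. So the relations $Y$ to be considered at $s'*d$ are those bounded by $w'(p)$, and $w'd$ fixes each of them. Hence
\[
(s'*d)[X:=Y]=s'[X:=Y]*d.
\]
Now apply the hypothesis and (2) to $s'[X:=Y]$. For $\forall^\theta x$ use $\crit d>\theta$ in the same way.

For (iv), let $p$ be the first label of $A$, and choose $e$ with $\crit e=p$ and $e(p)\ge q$. If $s\models A$, then $s*e\models A$. For admissible $s$, $we$ fixes the values of the free variables of $A$. So $s\models eA$ by Lemma 3(ii), and we take $A'=eA$.

For (v), rename bound variables to avoid clashes. The substitution does not increase $b$ on any subformula of $B$, and $\Delta(Y)\le p$ for all $Y$ free in $C$. So $B[C/X]$ is a version. For admissible $s=(w,m,\nu)$ let
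\[
Y_s=\{(e,\bar y):\text{each }|y_i|<e(w(\theta)),\text{ and }(es)[\bar x:=\bar y]\models C\}.
\]
This is a Kripke relation, and $eY_s=Y_{es}$. If $\crit c>w(b(C))$, then $Y_{cs}=Y_s$, by Lemma 3 and the equation $e(cs)=(ec)(es)$. Applying this at every $es$ shows that $Y_s$ is bounded by $w(p)$. An induction on formulas, using $eY_s=Y_{es}$, gives
\[
s[X:=Y_s]\models\sh\sigma B\quad\text{iff}\quad s\models\sh\sigma B[C/X].
\]
Thus $\sigma$ is a witness.
\end{proof}

\begin{lemma}
If $A$ and $A'$ are versions of the same formula, at the same level and in the same context, then $A\Vdash A'$.
\end{lemma}

\begin{proof}
Induct on the formula, for all contexts at once. The atomic case is trivial. The cases of $\to$ and $\forall x$ follow from Lemma 4(i)--(iii).

Let $A=\forall^pX\sh\sigma B$ and $A'=\forall^{p'}X\sh{\sigma'}B'$. By Lemma 4(iv) we may assume $p\ge p'$. In the context $\Delta[X:=p']$ both $B$ and $B'$ are versions, and $\sigma$ witnesses $A\Vdash B$. By induction $B\Vdash B'$. Lemma 4(iii) finishes the proof.
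\end{proof}

By \emph{minimal logic} we mean second order natural deduction with the introduction and elimination rules for $\to$ and $\forall$, and no rule for $\bot$. Arbitrary formulas may be substituted for relation variables, so full comprehension is included.

\begin{theorem}
Suppose $\varphi$ is derivable from $\varphi_1,\dots,\varphi_n$ in minimal logic, using constants of height less than $\theta$. Then $A_1,\dots,A_n\Vdash A$ for all versions of these formulas, in every context.
\end{theorem}

\begin{proof}
Induct on the derivation. Lemma 5 handles assumptions, and lets us replace any version by another. Lemma 4(iv),(v) handle the elimination of $\forall X$, and Lemma 4(i)--(iii) handle the other rules.
\end{proof}

Call a sentence \emph{valid} at level $\theta$ if $\Vdash A$ for one, hence every, version $A$.

We now describe $S$. Put
\[
u=j^5,\qquad k=(u\circ u)u,\qquad \lambda_i=F(10+5i).
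\]
Then $\crit k=\lambda_0$. Also $k\circ u^2=u^3$, so $k(\lambda_i)=\lambda_{i+1}$. The constants of $S$ are $\nil$ and
\[
\mathbf z=[u,1],\qquad \mathbf a=[u^2,1],\qquad \mathbf b_i=[\id,\lambda_i],\qquad \mathbf c_i=[k,\lambda_i]\qquad(i\in\omega).
\]
As $F(1)=1$, their heights are $F(6)$, $F(11)$, $\lambda_i$ and $\lambda_{i+1}$. Write $x\prec y$ for $R(\mathbf z,x,y)$, and call $\langle x,\nil\rangle$ the successor of $x$. The theory $S$ has classical second order logic with full comprehension, and these axioms.
\begin{enumerate}
\item[(S1)] The equality axioms hold. Pairing is injective and never gives $\nil$. $\Num$ contains $\nil$ and is closed under successor and the primitive recursive function symbols, which satisfy their defining equations on it.
\item[(S2)] $\sqsubset$ is the strict part of a linear preorder, and includes $\prec$. Each $\{x:x\sqsubset y\}$ is closed under pairing. If $\Num(x)$, then $x\sqsubset\mathbf b_0$. Also $\mathbf z\sqsubset\mathbf b_0$, $\mathbf a\sqsubset\mathbf b_1$ and $\mathbf b_i\sqsubset\mathbf b_{i+1}$, and $\mathbf c_i$ is equivalent to $\mathbf b_{i+1}$ in the preorder.
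\item[(S3)] $\Ap(\mathbf c_i,\cdot,\cdot)$ is the graph of a function $k_i$ with domain $\{x:x\sqsubset\mathbf b_i\}$. The function $k_0$ is the identity, $k_i\subseteq k_{i+1}$, $k_{i+1}(\mathbf b_i)=\mathbf b_{i+1}$, and $\mathbf a\prec k_1(\mathbf a)$.
\item[(S4)] $\Fe$ contains $\nil$ and is closed under successor.
\item[(S5)] If $k_i(\bar x)=\bar y$, then $\varphi(\bar x)\to\varphi(\bar y)$. Here $\varphi$ is any formula with no free variables other than $\bar x$ and no constants other than $\nil$.
\item[(S6)] $\forall Y\,[\,\forall y(\forall x(x\prec y\to Yx)\to Yy)\to Y\mathbf a\,]$.
\end{enumerate}
Thus (S5) says that $k_i$ is elementary, and (S6) says that $\mathbf a$ lies in the well founded part of $\prec$.

Let $\varphi^N$ result from $\varphi$ by putting $\neg\neg$ before each atomic subformula other than $\bot$.

\begin{theorem}
If $S$ proves a sentence $\varphi$, then $\varphi^N$ is valid at level $\lambda_n$ for all large $n$.
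\end{theorem}

\noindent\emph{Proof.}
Minimal logic proves $\neg\neg\psi^N\to\psi^N$ for every $\psi$, so the translation turns classical derivations into minimal ones. By Theorem 6 it is enough to treat finitely many axioms. Let $\theta=\lambda_n$ exceed the heights of all constants in the derivation. Put
\[
g=j^{10+5n},\qquad h=gj.
\]
Then $\crit h=g(0)=\theta$, $h(\theta)=g(1)$, $gu=h^5$, and $h^5(\theta)=k(\theta)$.

The axioms (S1)--(S3) can be written as universal closures of formulas
\[
P_1\to\cdots\to P_l\to\forall y\neg Q_1\to\cdots\to\forall y\neg Q_{l'}\to\bot, \tag{3}
\]
where the $P$'s and $Q$'s are atomic and arrows associate to the right. In minimal logic (3) implies its translation.

For every $w$, these axioms are true in the ordinary sense in $\{x\in D:|x|<w(\theta)\}$, when $w$ is applied to the constants. Indeed, by Lemma 2(iv), $k_i$ is then the map $x\mapsto(wk)x$ on $\{x:|x|<w(\lambda_i)\}$. By Lemma 2(ii), $k\mathbf a=[u^2\circ u,1]$, so $R(\mathbf z,\mathbf a,k\mathbf a)$ holds, and $w$ preserves this. The relation $\prec$ raises heights because $(wu)(w(1))>w(1)$. The rest is immediate.

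Consequently, at an admissible state satisfying the $P$'s, some $Q_i$ holds for a $y$ of height less than $w(\theta)$. Choose the versions $\forall^\theta y\sh h(Q_i\to\sh\sigma\bot)$ with a common $\sigma$. Then $h\circ\sigma$ witnesses that the hypotheses of (3) entail $\bot$. So the closure of (3) is valid.

For (S4), $h$ witnesses $\Fe(x)\Vdash\Fe(\langle x,\nil\rangle)$, and $\Fe(\nil)$ holds at every state. These axioms also imply their translations.

The translation of (S5) for $\varphi$ follows from (S5) for $\varphi^N$. The translation of (S6) follows from Lemma 7.2 on substituting $\neg\neg Y$ for $Y$. So two lemmas remain.

\begin{sublemma}
Each instance of {\rm(S5)} with $\lambda_{i+1}<\theta$ is valid.
\end{sublemma}

\begin{proof}
Let $A$ be a version of $\varphi(\bar x)$. Both $kA$ and $h^5A$ are versions of $\varphi$ at level $k(\theta)$. By Lemma 5 at that level, some $c$ with $\crit c\ge k(\theta)$ witnesses $kA\Vdash h^5A$.

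Display only the relevant values of an assignment. Suppose $(w,m,\bar x)\models A$ and $\bar y=(wk)\bar x$, where all these values have height less than $w(\theta)$. By Lemma 3(i), $(w\circ k,m,\bar y)\models A$. By Lemma 3(ii), $(w,m,\bar y)\models kA$. Since $wc$ fixes $\bar y$, we get $(w\circ c,m,\bar y)\models h^5A$, that is,
\[
(w\circ c\circ h^5,m,\bar y)\models A.
\]
This state is $(w,m,\bar y)*(c\circ h^5)$. So the high element $c\circ h^5$ witnesses that the hypotheses of the axiom entail its conclusion.
\end{proof}

\begin{sublemma}
The following sentence is valid:
\[
\forall Y\,[\,\forall y(\bot\to Yy)\to\forall y(\forall x(x\prec y\to Yx)\to Yy)\to Y\mathbf a\,].
\]
\end{sublemma}

\begin{proof}
Let $\Delta(Y)=p=g(1)=h(\theta)$. Put $B=\forall^\theta x\sh h(x\prec y\to\sh hYx)$. Then $b(B)=h^3(\theta)$, so the two hypotheses have the versions
\[
H_1=\forall^\theta y\sh h(\bot\to\sh hYy),\qquad H_2=\forall^\theta y\sh h(B\to\sh{h^4}Yy).
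\]
It suffices to show $H_1,H_2\Vdash Y\mathbf a$.

Fix $m$. Call a pair $(w,Y)$ \emph{progressive} if $Y$ is a Kripke relation bounded by $w(p)$ and $(w,m,Y)\models H_1,H_2$. Then $(e\circ w,eY)$ is also progressive. If $(w,Y)$ is progressive and $|y|<w(\theta)$, then $y\mathrel\varepsilon(wh^5)Y$ provided that one of the following holds:
\begin{enumerate}
\item[(a)] $m\le w(\theta)$;
\item[(b)] $x\mathrel\varepsilon eY$ for all $e\in E$ and $x\in D$ with $R((e\circ w)\mathbf z,x,ey)$.
\end{enumerate}
In case (a) use $H_1$. In case (b) the state $(w,m,Y,y)$ satisfies $B$, and we use $H_2$.

We claim that if $(w,Y)$ is progressive, $\crit t\ge w(0)$, and $y=[t,w(1)]$ has height less than $w(\theta)$, then
\[
y\mathrel\varepsilon\bigl((wg)(t\circ wu)\bigr)Y. \tag{4}
\]
The proof is by lexicographic induction on the pair of natural numbers
\[
\bigl(\max(m-w(\theta),0),\ |y|\bigr).
\]
Let $\sigma=(wg)t$. Then $\crit\sigma\ge w(\theta)$, so $\sigma$ fixes $y$ and $w\mathbf z$. Moreover
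\[
(wg)(t\circ wu)=\sigma\circ wh^5=((\sigma\circ w)h^5)\circ\sigma .
\]
So (4) follows once (a) or (b) is verified for $y$ and the progressive pair $(\sigma\circ w,\sigma Y)$. If $m\le w(\theta)$, then (a) holds. Assume $w(\theta)<m$; we verify (b).

Given $e$, put $w'=e\circ w$, $Y'=eY$ and $g'=w'g$. Suppose $R(w'\mathbf z,x,ey)$. Since $e\circ\sigma=e\sigma\circ e$ and $e\sigma=g'(et)$, we have to show
\[
x\mathrel\varepsilon(g'(et))Y'. \tag{5}
\]
Now $ey=[et,w'(1)]$ and $w'\mathbf z=[w'u,w'(1)]$, and every representative of the latter class has critical point $w'(0)$. By the definition of $R$ and Lemma 2(ii), there are $t',d$ with critical points at least $w'(0)$ such that
\[
x=[t',w'(1)],\qquad [et,w'(1)]=[d\circ t'\circ w'u,\,w'(1)]. \tag{6}
\]
We have $|x|<|ey|<w'(\theta)$. If $w'(\theta)>w(\theta)$, the first coordinate of the induction has dropped. Otherwise $\crit e>w(\theta)$, and then $|x|<|y|$. In either case the induction hypothesis applies to $(w',Y')$ and $t'$, giving
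\[
x\mathrel\varepsilon\bigl(g'(t'\circ w'u)\bigr)Y'.
\]
The element $g'd$ has critical point at least $w'(\theta)$, so it fixes $x$. Applying it, we get
\[
x\mathrel\varepsilon\bigl(g'(d\circ t'\circ w'u)\bigr)Y'.
\]
Finally $g'(w'(1))=w'(p)$, so applying $g'$ to (6) gives
\[
[g'(et),w'(p)]=[g'(d\circ t'\circ w'u),w'(p)].
\]
As $Y'$ is bounded by $w'(p)$, Lemma 2(iv) yields (5). This proves the claim.

Taking $t=wu^2$ in (4) gives $w\mathbf a\mathrel\varepsilon(wh^{15})Y$. This holds for every $m$, so $h^{15}$ is the required witness.
\end{proof}

Theorem 7 is now proved. Let $\Nat(x)$ say that $x$ belongs to every set which contains $\nil$ and is closed under successor.

\begin{corollary}
Let $\rho$ be primitive recursive, and suppose $S$ proves
\[
\forall x\in\Nat\ \exists y\in\Nat\ \ \rho(x,y)=\nil .
\]
Then there is an $\ell$ such that for each $n$, some $y\le F(\ell(n+1))$ satisfies $\rho(n,y)=0$.
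\end{corollary}

\begin{proof}
Let $\psi(x)$ be $\forall y(\Fe(y)\to\rho(x,y)=\nil\to\bot)$. In minimal logic $\psi$ implies $\psi^N$. By (S4), $S$ proves $\Nat\subseteq\Fe$, and hence $\Nat(x)\to\psi(x)\to\bot$. Let $A$ and $B$ be versions of $\Nat^N$ and $\psi$ at a large level $\theta=\lambda_i$. By Theorems 6 and 7 there are witnesses $c_0,c_1,c_2$ to
\[
\Vdash A(\nil),\qquad A(x)\Vdash A(\langle x,\nil\rangle),\qquad A(x),B(x)\Vdash\bot .
\]
Starting at $w=\id$, we find that $(c_0\circ c_1^n,m,\underline n)\models A$ for all $m$ and $n$.

Suppose no $y<m$ satisfies $\rho(n,y)=0$. Then every state $(w,m,\underline n)$ satisfies $B$, because $y\le w'(\theta)$ and $\rho(n,y)=0$ together imply $m\le w'(\theta)$. Therefore
\[
m\le(c_0\circ c_1^n\circ c_2)(\theta).
\]
Taking $m$ to be one more than the right side, we see that there is a solution $y$ no larger than the right side. By Lemma 1 that number is at most $j^{\ell(n+1)}(0)$, for some $\ell$ independent of $n$.
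\end{proof}

We turn to the models of $S$. From here on $j$ denotes an embedding of sets. A \emph{hierarchy} is a continuous increasing sequence of transitive sets $H_\alpha$, with $H_0=\emptyset$, such that $H_{\alpha+1}$ consists of subsets of $H_\alpha$ and contains all those definable over $H_\alpha$ with parameters. The ordinals of $H_\alpha$ are then those below $\alpha$. The next lemma will be used for hierarchies inside possibly ill founded models. Its proof does not require $j$ to belong to the model.

\begin{lemma}
Let $r\ge2$ and $\kappa_0<\cdots<\kappa_{r+1}$. Let $j:H_{\kappa_r}\to H_{\kappa_{r+1}}$ be elementary and the identity on $H_{\kappa_0}$. Suppose $j(\kappa_i)=\kappa_{i+1}$ for $i<r$, and $j(H_\alpha)=H_{j(\alpha)}$ for $\alpha<\kappa_r$. Then $H_{\kappa_0},\dots,H_{\kappa_r}$ is an elementary chain of models of {\rm ZF}, and for $i<r$ the set $H_{\kappa_i}$ is the $V_{\kappa_i}$ of $H_{\kappa_r}$.
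\end{lemma}

\begin{proof}
Since $j$ fixes $H_{\kappa_0}$ pointwise and sends it to $H_{\kappa_1}$, the former is an elementary substructure of the latter. Applying $j$ repeatedly gives the chain.

The least ordinal moved, $\kappa_0$, is a limit. So extensionality, foundation, pairing, union and infinity hold. An instance of separation or collection with parameters in $H_{\kappa_0}$ has a witness in $H_{\kappa_0+1}$. It therefore holds in $H_{\kappa_1}$, and so in $H_{\kappa_0}$.

For the power set axiom, let $x\in H_{\kappa_0}$, and let $y\in H_{\kappa_1}$ be a subset of $x$. Then $j(y)=y$, so $j$ fixes the least $\alpha$ with $y\in H_{\alpha+1}$. Every ordinal in $[\kappa_0,\kappa_1)$ is moved, so $y\in H_{\kappa_0}$. Thus the power set of $x$ in the sense of $H_{\kappa_1}$ belongs to $H_{\kappa_0+1}$, and we conclude as before.

The last assertion holds because, by elementarity, $H_{\kappa_i}$ and $H_{\kappa_r}$ have the same $V_\beta$ for $\beta<\kappa_i$.
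\end{proof}

\begin{lemma}
Let $\mathfrak M$ be a countable Henkin model of $S$. There are a countable model $N$ of {\rm ZF}, whose natural numbers are isomorphic to $\Nat^{\mathfrak M}$, an elementary $j:N\to N$, and ordinals $\kappa_0<\kappa_1<\cdots$ of $N$, such that $j$ is the identity on $V^N_{\kappa_0}$, and for all $i$, $j(\kappa_i)=\kappa_{i+1}$ and $j\res V_{\kappa_i}^N\in N$.
\end{lemma}

\begin{proof}
Work in $\mathfrak M$, and write $k$ for any $k_i$ with a large enough domain. The definitions below use only the parameter $\mathbf z$, which $k$ fixes. By (S5) they are all preserved by $k$.

Let $W$ be the well founded part of $\prec$, prewellordered by rank. Then $\mathbf a$ and $k(\mathbf a)$ lie in $W$. Put $x<y$ if some $y'\in W$ with $y'\sqsubset y$ has greater rank than every $x'\in W$ with $x'\sqsubset x$. This is a prewellordering of all individuals, and $x<y$ implies $x\sqsubset y$. Call its classes ordinals, and let $\|x\|$ be the class of $x$.

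We claim that $\mathbf b_0<\mathbf b_1$. Otherwise, since $\mathbf a\sqsubset\mathbf b_1$, the rank of $\mathbf a$ is at most that of some member of $W$ which is $\sqsubset\mathbf b_0$. Descending along $\prec$, we find an $x\sqsubset\mathbf b_0$ of the same rank as $\mathbf a$. As $k(x)=x$, the element $k(\mathbf a)$ has that rank too. This contradicts $\mathbf a\prec k(\mathbf a)$. By (S5), the ordinals $\kappa_i=\|\mathbf b_i\|$ are therefore strictly increasing.

Define names and their values by recursion. Let $H_\alpha$ be the set of values of names of level less than $\alpha$. A name of level $\alpha$ is a triple $\langle c,\varphi,\bar t\rangle$, coded by pairing. Here $\|c\|=\alpha$, $\varphi\in\Nat$ codes a formula in $\in$ and one more binary predicate, and $\bar t$ is a finite list of names of lower level. Its value is the set defined by $\varphi$, from the values of $\bar t$, over $(H_\alpha,\in,J_c)$, where
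\[
J_c=\{(\val t,\val t'):t,t'\text{ are names of level}<\alpha\text{ and }\Ap(c,t,t')\}.
\]
Names of level $0$ have value $\emptyset$. Formally, the recursion defines the relations $\val t\in\val t'$ and $\val t=\val t'$ on individuals. Pairing and full comprehension provide the satisfaction relations and justify the recursion. Each step has a unique solution, so no choice is used.

The $H_\alpha$ form a hierarchy. By (S2) and induction, every name of level less than $\kappa_i$ is $\sqsubset\mathbf b_i$. So (S5) shows that
\[
j(\val t)=\val k(t)
\]
defines compatible elementary embeddings $H_{\kappa_i}\to H_{\kappa_{i+1}}$. They satisfy $j(\|x\|)=\|k(x)\|$ and $j(H_\alpha)=H_{j(\alpha)}$, and $j$ is the identity on $H_{\kappa_0}$.

Let $N$ be the union of the $H_{\kappa_i}$ over standard $i$. By Lemma 9, $N\models{\rm ZF}$, $V^N_{\kappa_i}=H_{\kappa_i}$, and $j:N\to N$ is elementary. Since $\|\mathbf c_i\|=\kappa_{i+1}$, the relation $J_{\mathbf c_i}$ belongs to $H_{\kappa_{i+1}+1}$. It is a restriction of $j$ whose domain includes $H_{\kappa_i}$. Finally, Dedekind's argument, carried out in $\mathfrak M$, shows that the finite ordinals and $\Nat$ are isomorphic, together with their primitive recursive functions.
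\end{proof}

\begin{lemma}
Let $N$ be as in Lemma 10, and let $n\in\omega$. There is a model of {\rm ZFC} with an $n$-huge cardinal and the same natural numbers as $N$.
\end{lemma}

\begin{proof}
Put $r=n+4$, and work in $N$. Call $\delta>\omega$ inaccessible if no member of $V_\delta$ can be mapped cofinally into $\delta$. Every map from a member of $V_{\kappa_0}$ to $\kappa_0$ is fixed by $j$. Hence $\kappa_0$ is inaccessible, and so is each $\kappa_i$.

Define forcings $P_\alpha$ recursively. The domain of a condition $p\in P_\alpha$ is a set of inaccessibles below $\alpha$, bounded in every inaccessible $\delta\le\alpha$. For $\beta\in\dom p$ we require
\[
p(\beta)\subseteq(\xi\times V_\beta)\times P_\beta\quad\text{for some }\xi<\beta.
\]
We read $p(\beta)$ as a $P_\beta$-name for a subset of $\xi\times V_\beta$, and require $p\res\beta$ to force that it is a function. Put $p'\le p$ if $\dom p\subseteq\dom p'$ and $p'\res\beta$ forces $p(\beta)\subseteq p'(\beta)$ for every $\beta\in\dom p$.

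As usual $P_\beta$ is a complete subforcing of $P_\alpha$ for $\beta<\alpha$. If $\delta$ is inaccessible, then $P_\delta\subseteq V_\delta$, and $P_\alpha\in V_\delta$ for $\alpha<\delta$. By density, the union $g_\beta$ of the functions at an inaccessible coordinate $\beta$ of a generic filter maps a subset of $\beta$ onto $V_\beta^N$.

We construct a master condition $q\in P_{\kappa_{r+1}}$, using the fact that $j\res P_{\kappa_r}\in N$. For $p\in P_{\kappa_r}$ we have $j(p)\res\kappa_1=p\res\kappa_0$. Let
\[
\dom q=\bigcup\{\dom j(p):p\in P_{\kappa_r}\}\setminus\kappa_1 .
\]
Suppose $\delta$ is inaccessible and $\kappa_i<\delta\le\kappa_{i+1}$. Each $\dom j(p)\cap\delta$ is bounded in $\delta$ and depends only on $p\res\kappa_i$. Since $P_{\kappa_i}\in V_\delta$, the set $\dom q\cap\delta$ is bounded in $\delta$.

For $\beta\in\dom q$ let $\beta^*$ be least with $j(\beta^*)>\beta$. Then $\beta^*<\beta$. Indeed $\beta^*\le\kappa_i$ if $\kappa_i<\beta<\kappa_{i+1}$, and $\beta^*=\kappa_{i-1}+1$ if $\beta=\kappa_i$. Let $q(\beta)$ be the canonical name for the union of the values of the names $j(p)(\beta)$, where $p$ ranges over the members of the generic filter on $P_{\beta^*}$ with $\beta\in\dom j(p)$. Since $P_{\beta^*}\in V_\beta$, one $\xi<\beta$ serves as a bound for all these names.

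Suppose that $q\res\beta$ is a condition, $p\in P_{\kappa_r}$ and $p'\in P_\beta$. Then
\[
p'\le q\res\beta\ \text{ and }\ p'\le p\res\beta\quad\text{imply}\quad p'\le j(p)\res\beta. \tag{7}
\]
To see this, consider $\gamma\in\dom j(p)\cap\beta$. If $\gamma<\kappa_1$, then $j(p)(\gamma)=p(\gamma)$. Otherwise $j(p)(\gamma)=j(p\res\gamma^*)(\gamma)$, and so $p'\res\gamma$ forces $j(p)(\gamma)\subseteq q(\gamma)\subseteq p'(\gamma)$.

It follows by induction on $\beta$ that $q\res\beta$ forces $q(\beta)$ to be a function. For let a generic filter on $P_\beta$ contain $q\res\beta$ and $p_1,p_2\in P_{\beta^*}$. It contains a common extension $p\in P_{\beta^*}$ of $p_1$ and $p_2$, and by (7) it contains $j(p)\res\beta$. That condition forces $j(p)(\beta)$ to be a function including $j(p_1)(\beta)$ and $j(p_2)(\beta)$. Thus $q$ is a condition.

Let $G\subseteq P_{\kappa_{r+1}}$ be generic over $N$ with $q\in G$, and put $G_0=G\cap P_{\kappa_r}$. By (7), $j$ maps $G_0$ into $G$. So $j$ extends to an elementary embedding $j^*:N[G_0]\to N[G]$ with $j^*(G_0)=G$. This uses only the forcing theorem, which holds in ZF. Let
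\[
A=\{(\beta,\xi,\eta):\beta<\kappa_{r+1},\ g_\beta(\xi)\in g_\beta(\eta)\},\qquad H_\alpha=L_\alpha[A].
\]
Then $j^*(A\cap\kappa_r^3)=A$, so $j^*(H_\alpha)=H_{j(\alpha)}$ for $\alpha\le\kappa_r$.

Each member of $H_\alpha$ is the value of a constructibility term, a finite object made of formulas and ordinals below $\alpha$. The map $j^*$ acts on such values by applying $j$ to the ordinals in the term. In particular it is the identity on $H_{\kappa_0}$. By Lemma 9, $M=H_{\kappa_r}$ satisfies ZF, and $V^M_{\kappa_i}=H_{\kappa_i}$ for $i<r$. Since $M$ contains $A\cap\alpha^3$ for all $\alpha<\kappa_r$, it can evaluate the terms for each such $H_\alpha$. So $M$ satisfies choice.

For $\beta=\kappa_{n+3}$, the model $M$ contains the relation $\{(\xi,\eta):(\beta,\xi,\eta)\in A\}$. Hence it contains the transitive collapse of that relation, which is $V^N_\beta$. So $j\res\kappa_{n+1}\in M$. By the description of $j^*$ on terms, $M$ contains
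\[
j^*\res V^M_{\kappa_{n+1}}:V^M_{\kappa_{n+1}}\to V^M_{\kappa_{n+2}}.
\]
In $M$, the family $\{X\subseteq\mathcal P(\kappa_n):j[\kappa_n]\in j^*(X)\}$ is thus a $\kappa_0$-complete normal fine ultrafilter. For each $i<n$ it contains the set of $x$ such that $x\cap\kappa_{i+1}$ has order type $\kappa_i$. The existence of such an ultrafilter implies that $\kappa_0$ is $n$-huge [8, Theorem 24.8].
\end{proof}

The converse rests on a descent of the kind used by Steel ([12]; [10, Theorem 9]). We also use Wehrung's theorem [13], in the form quoted in [10]. Put $x_{(1)}=x$ and $x_{(i+1)}=x_{(i)}x$. Then the left distributive algebra with one generator $x$ and the relation $x_{(l+1)}=x$ is $A_r$, where $2^r$ is the largest power of $2$ dividing $l$.

\begin{lemma}
If there is an $(n+2)$-huge cardinal, then $\pi_r(1)\ge n-1$ for some $r$.
\end{lemma}

\begin{proof}
Let $j$ witness the hypothesis, with critical sequence $\kappa_0,\kappa_1,\dots$, and put $\theta=\kappa_n$. Then $\theta$ is inaccessible, and $V_\theta$ is an elementary substructure of $V_{\kappa_{n+2}}$. For $X,Y\subseteq V_\theta$ let
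\[
X\cdot Y=\{y\in V_\theta:(Y\cap V_{\operatorname{rank}(y)+1},\,y)\in X\}.
\]
For limit $\mu<\theta$, the set $(X\cdot Y)\cap V_\mu$ is obtained from $X\cap V_\mu$ and $Y\cap V_\mu$ by the same definition in $V_\mu$.

For an embedding $a$, let $T_a=\{(x,y)\in V_\theta:x\in\dom a,\ y\in a(x)\}$. Let $\mathcal T$ be the set of all $T_a$ with $a:V_\theta\to V_\eta$ elementary and $\eta<\kappa_{n+2}$. The \emph{order} of a member of $\mathcal T$ is the least possible $\eta$. If $I=T_{\id}$, then $I\cdot Y=Y$ for all $Y$.

Suppose $T_a\in\mathcal T$ is not $I$, with $a:V_\theta\to V_\eta$ and $\eta$ least. There is a limit $\mu<\theta$ with $a(\mu)\ge\theta$. Otherwise $a$ would restrict to a nontrivial embedding of some $V_{\lambda+2}$ into itself, which Kunen's theorem [9] forbids. We have
\[
T_a\cdot Y=a(Y\cap V_\mu)\cap V_\theta .
\]
So by elementarity $T_a\cdot(X\cdot Y)=(T_a\cdot X)\cdot(T_a\cdot Y)$.

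Let also $T_b\in\mathcal T$. By reflection from $V_{\kappa_{n+2}}$, the set $V_\theta$ contains an elementary $b':V_{\mu'}\to V_\zeta$, with $\mu'>\mu$ a limit, such that $T_{b'}\cap V_\mu=T_b\cap V_\mu$. Then
\[
T_a\cdot T_b=T_{a(b')}.
\]
Moreover $a(b')$ embeds $V_\theta$ elementarily into $V_{\eta'}$, where $\eta'=a(b')(\theta)<a(\zeta)<\eta$. Thus $T_a\cdot T_b$ lies in $\mathcal T$ and has smaller order than $T_a$.

So $\mathcal T$ is left distributive. Put $J=T_j$. The orders of $J_{(1)},J_{(2)},\dots$ decrease until some $J_{(l)}=I$, and then $J_{(l+1)}=J$. By Wehrung's theorem there is a homomorphism from some $A_r$ to $\mathcal T$ sending $1$ to $J$.

Put $J_0=J$ and $J_{i+1}=J\cdot J_i$. For $i<n$, the least $\alpha$ with $(\alpha,\alpha)\in J_i$ is $\kappa_i$. So $J_1,\dots,J_{n-1}$ are distinct, and each is the image of an entry in the row of $1$ in $A_r$.
\end{proof}

\begin{theorem}[ZFC]
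\begin{enumerate}
\item[(i)] {\rm(U)} holds if and only if {\rm HUGE} is 1-consistent.
\item[(ii)] If {\rm(U)} holds, then $F$ and $f$ eventually dominate every recursive function which is provably total in {\rm HUGE}.
\item[(iii)] If {\rm ZFC} is consistent, it does not prove {\rm(U)}. The same is true of {\rm HUGE}.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma 12, for each $n$ the theory HUGE proves the $\Sigma^0_1$ sentence $\exists r\ \pi_r(1)\ge n$. If HUGE is 1-consistent, all these sentences are true, and (U) follows.

Now assume (U). Suppose HUGE proves $\forall x\exists y\ \rho(x,y)=0$, with $\rho$ primitive recursive. For some $n$, an $n$-huge cardinal suffices for the proof. By Lemmas 10 and 11 the sentence holds in $\Nat^{\mathfrak M}$ for every countable Henkin model $\mathfrak M$ of $S$. By the completeness theorem, $S$ proves its relativization to $\Nat$. Corollary 8 shows that the sentence is true. Taking $\rho$ independent of $x$ completes (i).

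For (ii), let $\phi$ be provably total in HUGE. So is
\[
\Phi(n)=\max\{i(\phi(i)+1):i\le n^2\}.
\]
Code computations so that each code is at least as large as its output. The previous paragraph and Corollary 8 give an $\ell$ with $\Phi(n)\le F(\ell(n+1))$ for all $n$. Taking $n=\lceil\sqrt i\,\rceil$, we obtain
\[
i(\phi(i)+1)<F(i)\quad\text{for all large }i.
\]
Since $F$ is the orbit of $0$ under a strictly increasing map, $f$ is nondecreasing. Hence $F(i)=\sum_{t<i}(f(t)+1)\le i(f(i)+1)$, and so $\phi(i)<f(i)$ for all large $i$.

By (i), ZFC + (U) proves the consistency of HUGE, and therefore of ZFC. So (iii) follows from G\"odel's second incompleteness theorem.
\end{proof}

\noindent{\bf Remarks.} By Lemma 12, (U) follows from the single sentence ``for every $n$ there is an $n$-huge cardinal.'' By Theorem 13 it does not follow from the instances of that sentence, if they are consistent with ZFC. Parts (i) and (iii) apply equally to the statements shown equivalent to (U) in [4, Theorem 4.4], among them the freeness of the algebra generated by $1$ in the inverse limit of the tables. We have not tried to weaken the base theory ZFC in part (i).

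\bigskip
\begin{center}{\bf References}\end{center}
\begin{enumerate}
\item[{[1]}] J. P. Aguilera and M. Iannella, Non-dyadic Laver algebras, arXiv:2610.06106.
\item[{[2]}] J. Cummings, Iterated forcing and elementary embeddings, in \emph{Handbook of Set Theory}, Springer, 2010, 775--883.
\item[{[3]}] R. Dougherty, Critical points in an algebra of elementary embeddings, \emph{Ann. Pure Appl. Logic} {\bf 65} (1993), 211--241.
\item[{[4]}] R. Dougherty and T. Jech, Finite left-distributive algebras and embedding algebras, \emph{Adv. Math.} {\bf 130} (1997), 201--241.
\item[{[5]}] H. Friedman, Classically and intuitionistically provably recursive functions, in \emph{Higher Set Theory}, Lecture Notes in Math. {\bf 669}, Springer, 1978, 21--27.
\item[{[6]}] H. Friedman, Finite functions and the necessary use of large cardinals, \emph{Ann. of Math.} {\bf 148} (1998), 803--893.
\item[{[7]}] G. Goldberg, Even ordinals and the Kunen inconsistency, arXiv:2006.01084.
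\item[{[8]}] A. Kanamori, \emph{The Higher Infinite}, second edition, Springer, 2003.
\item[{[9]}] K. Kunen, Elementary embeddings and infinitary combinatorics, \emph{J. Symbolic Logic} {\bf 36} (1971), 407--413.
\item[{[10]}] R. Laver, On the algebra of elementary embeddings of a rank into itself, \emph{Adv. Math.} {\bf 110} (1995), 334--346. Theorem numbers refer to arXiv:math/9204204.
\item[{[11]}] R. Qi, Notes on Laver tables, arXiv:2501.06733, version of July 2026.
\item[{[12]}] J. Steel, The well-foundedness of the Mitchell order, \emph{J. Symbolic Logic} {\bf 58} (1993), 931--940.
\item[{[13]}] F. Wehrung, Gerbes primitives, \emph{C. R. Acad. Sci. Paris} {\bf 313} (1991), 357--362.
\end{enumerate}

\end{document}
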